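\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\title{A Proof of Thomassen's Conjecture\\ on Spanning Bipartite Subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Thomassen conjectured in 1989 that a graph whose connectivity is large enough in terms of $k$ has a spanning bipartite $k$-connected subgraph. All previous general bounds on the connectivity needed grow with the number of vertices. We prove the conjecture, with a bound that is polynomial in $k$.
\end{abstract}

\section{Introduction}

A maximum cut of a graph $G$ contains at least half of the edges at each vertex, since otherwise that vertex could change sides. As Erd\H{o}s observed, minimum degree $2k-1$ therefore forces a spanning bipartite subgraph of minimum degree $k$. Moving a whole set of vertices shows, as Thomassen observed, that the same holds for edge-connectivity; see \cite{DF}.

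The argument says little about vertex cuts, because the edges that survive in a cut may all meet one vertex. Recall that a graph is \emph{$k$-connected} if it has more than $k$ vertices and stays connected when fewer than $k$ vertices are deleted. All our graphs are finite and simple. Thomassen \cite[Conjecture 7]{T89} proposed the following.

\begin{conj}\label{conj}
There is a function $f$ such that, for every $k$, every $f(k)$-connected graph has a spanning bipartite $k$-connected subgraph.
\end{conj}

Delcourt and Ferber \cite{DF} proved that connectivity $10^{10}k^3\log n$ suffices for graphs on $n$ vertices. Yuster \cite{Yuster} lowered this to $22k^2\log_2 n$, and noted that connectivity $3$ suffices when $k=2$. Gutin, Hao and Zhou \cite{GHZ} obtained $O(k\log(n/k))$. Christoph, Hunter and Sudakov \cite{CHS} showed that connectivity $O(k)$ suffices when $k=\omega(\log n)$. For fixed $k\ge3$, none of these results gives a bound independent of $n$. We prove Conjecture \ref{conj} in full.

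\begin{thm}\label{main}
There is an absolute constant $C$ such that, for every $k\geq 1$, every $Ck^{140}$-connected graph has a spanning bipartite $k$-connected subgraph.
\end{thm}

We have made no effort to reduce the exponent, and we do not know whether $f$ can be linear.

As in \cite{DF,Yuster,GHZ}, we cut the graph into bipartite pieces and exchange their colour classes at random. The difference lies in the choice of the pieces. Starting from a largest $k$-connected bipartite subgraph, we pass to an extremal set $P$ in which no bipartite piece outside $P$ has very many neighbours. The rest of the graph then splits into \emph{sources}, which come close to this limit, and \emph{gates}, which are well attached to earlier pieces. Sources with similar neighbourhoods in $P$ form a \emph{class}. Extremality forbids joining sources of two classes, and it also forbids joining sources of one class with opposite colourings. The second fact shows that each class is well attached to the pieces that follow it. A random colouring and a count that does not involve $n$ then contradict the first.

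\section{Preliminary Tools}

Throughout, $k\ge2$ is fixed, $G=(V,E)$ is a graph, and the constants in $O(\cdot)$ are absolute.

\subsection{Mader's Theorem}

We use the following result of Mader \cite{Mad} once, to get started.

\begin{thm}\label{mader}
A graph with average degree at least $4r$ contains an $r$-connected subgraph.
\end{thm}

Applying it to a maximum cut gives a corollary that also appears in \cite{DF}.

\begin{cor}\label{start}
A graph with average degree at least $8r$ contains an $r$-connected bipartite subgraph.
\end{cor}

\subsection{Merging Cells}

Vertices are coloured red or blue, and subsets of a coloured set inherit its colouring. To \emph{flip} a set is to exchange the colours on it. An edge is \emph{good} if its ends have different colours, and \emph{bad} otherwise.

Let $B$ be a coloured set of vertices. A \emph{connector} of $B$ is a vertex outside $B$ with at least $k$ neighbours of each colour in $B$. We call $B$ \emph{solid} if $|B|\ge4k$ and, however the connectors are coloured, the good edges among $B$ and its connectors form a $k$-connected graph. Thus a solid set together with its connectors spans a $k$-connected bipartite subgraph, and the colours of the connectors can be decided later. A \emph{cell} is a solid set or a single coloured vertex.

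Let $A$ be a cell and $Y\subseteq V$. If $A=\{x\}$, an \emph{$r$-fan} from $A$ to $Y$ consists of $r$ edges from $x$ to $Y$. If $A$ is solid, it consists of $r$ disjoint paths, each of which is an edge from $A$ to $Y$ or a single vertex of $A\cap Y$. Each path has a \emph{start} in $A$ and an \emph{end} in $Y$, and the ends are distinct. A path or a fan is \emph{good} if all its edges are good.

\begin{lem}\label{merge}
\begin{enumerate}[$(i)$]
\item Let $B$ be a coloured set with $|B|\ge4k$. If the good edges in $B$, together with complete graphs on some solid subsets of $B$, form a $k$-connected graph, then $B$ is solid.
\item If $B$ is solid and a cell $A$ has a good $k$-fan to $B$ in a common colouring, then $A\cup B$ is solid.
\item Two disjoint solid sets with $k$ common connectors have a solid union.
\end{enumerate}
\end{lem}

\begin{proof}
For $(i)$, colour the connectors of $B$ and delete fewer than $k$ vertices. A connector of a solid set $A\subseteq B$ lies in $B$ or is a connector of $B$, so the surviving vertices of $A$ lie in one component. Hence so do the surviving vertices of $B$, and each surviving connector has a good edge to them. Part $(ii)$ follows from $(i)$. In $(iii)$, the two $k$-connected graphs share $k$ vertices, and every further connector of the union has $k$ good edges to it.
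\end{proof}

\subsection{Main Technical Lemmas}

Let $\mathcal C$ be a family of cells that covers a coloured set $X$. A vertex is \emph{private} if it lies in exactly one member of $\mathcal C$, and \emph{shared} otherwise. A good edge within $X$ is \emph{loose} if no member contains both its ends. Write $\sigma$ for the number of pairs $(x,C)$ with $C\in\mathcal C$ and $x\in C$ shared, and $e$ for the number of loose edges. The proof of the next lemma minimizes a cost modelled on the rank formula of Lov\'asz and Yemini \cite{LY}.

\begin{lem}\label{cover}
Let $X$ be a coloured set and $\mathcal A$ a family of solid subsets of $X$. There is a family $\mathcal C$ of cells with union $X$ such that each set of $\mathcal A$ lies in a member of $\mathcal C$ and
$$\sigma+e\le 4k^2u,$$
where $u$ is the number of members that have a private vertex.
\end{lem}

\begin{proof}
If $|X|<4k$, take single vertices. Otherwise consider the families $\mathcal D$ of subsets of $X$, each of size at least $4k$, such that every set of $\mathcal A$ lies in a member. Choose one that minimizes
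$$\sum_{D\in\mathcal D}(4k|D|-4k^2)+\#\{\text{good edges in $X$ that lie in no member}\}.$$
We claim that each $D\in\mathcal D$ is solid. If not, Lemma \ref{merge}$(i)$ gives proper subsets $D_1,D_2$ with union $D$ and $|D_1\cap D_2|<k$, such that every good edge and every set of $\mathcal A$ inside $D$ lies in one of them.

If both have size at least $4k$, replacing $D$ by $D_1,D_2$ lowers the cost. If only $D_1$ does, replace $D$ by $D_1$. This saves $4k$ for each vertex of $D\setminus D_1$, and each such vertex has fewer than $4k$ good edges in $D$. If neither does, delete $D$. This saves $4k|D|-4k^2$ and uncovers at most $2k(|D|+k)$ edges, which is less because $|D|\ge4k$. The claim follows.

Let $X_0$ be the set of uncovered vertices, and add them to $\mathcal D$ as single vertices to obtain $\mathcal C$. We have $\sum|D|-|\bigcup\mathcal D|\ge\sigma/2$. Comparing the cost with that of $\{X\}$ therefore gives $2k\sigma+e\le4k^2|\mathcal D|+4k|X_0|$. At most $\sigma/(4k)$ members have no private vertex, so the right side is at most $4k^2u+k\sigma$.
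\end{proof}

The next lemma says that everything which can be attached to a set $X$, step by step, lies in few cells. The bound does not depend on the number of steps.

\begin{lem}\label{closure}
Let $r\ge16k^3$. In a common colouring, let $X$ be a set of vertices and $A_1,\dots,A_p$ cells. Suppose that each $A_i$ with $i>q$ has a good $r$-fan to $X\cup A_1\cup\dots\cup A_{i-1}$. Then $\bigcup A_i$ can be covered by
$$O\left(q+\frac{k^2|X|\log r}{r}\right)$$
cells contained in $X\cup\bigcup A_i$.
\end{lem}

\begin{proof}
Apply Lemma \ref{cover} to $X\cup\bigcup A_i$ and the solid sets $A_i$. Call a member \emph{essential} if it has a private vertex outside $X$, and let $u'$ be the number of essential members. Then $u\le u'+|X|$.

For an essential member $C$, let $A_i$ be the first cell that contains such a vertex of $C$. Then $A_i\subseteq C$, and different members give different $i$. Suppose that $i>q$. No end of the fan of $A_i$ is a private vertex of $C$ outside $X$. So each path of the fan gives its own shared vertex of $C$, private vertex of $C$ in $X$, or loose edge at a private vertex of $C$. Summing over $C$,
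$$r(u'-q)\le\sigma+|X|+2e\le8k^2(u'+|X|)+|X|.$$
Hence $u'\le2q+18k^2|X|/r$, and $M:=\sigma+e+|X|=O(k^2(q+|X|))$. The inessential members have total size at most $M$.

Select $A_1,\dots,A_q$, the essential members, and the at most $M/r$ inessential members of size at least $r$. This covers every solid $A_i$. A vertex $x$ that still needs covering is shared or lies in $X$, so there are at most $M$ of them, and each has $r$ good edges. At most $4M/r$ of them meet $r/2$ loose edges, and we select those individually. For any other such $x$, the members containing $x$ have total size at least $r/2$.

We finish by the alteration method \cite{AS}. Select each inessential member $C$ independently with probability $\min(1,2|C|\ln r/r)$, and then select individually the vertices still missed. Each is missed with probability at most $1/r$. In expectation we have selected $O(q+u'+M\log r/r)$ cells, which gives the bound because $k^2\log r/r=O(1)$.
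\end{proof}

\section{Highly Connected Graphs}

We now prove Theorem \ref{main}; for $k=1$ a spanning tree suffices. Let $C_0$ be a sufficiently large absolute constant, divisible by $1000$. The constants in $O(\cdot)$ do not depend on it. Put
$$t=C_0k^5,\quad d=t^4,\quad s=t^5,\quad \alpha=t^6,\quad \beta=t^7,\quad N=t^{14},$$
$$m=4k\beta^2,\quad w=C_0m,\quad T=kw,\quad K=10N^2.$$
Note that $T\le N^2$ and $K=O(C_0^{28}k^{140})$. Suppose, for a contradiction, that $G$ is $8K$-connected and has no spanning bipartite $k$-connected subgraph.

\subsection{Sources and Gates}

A \emph{blob} is a cell that is a single vertex or has at least $s$ vertices. Let $B$ be a blob and $Y$ a set disjoint from it. For $x\in Y$ and a colour $c$, the \emph{weight} of the pair $(x,c)$ is the number of neighbours of $x$ in $B$ that have colour $c$, truncated at $k$. The pair is \emph{saturated} if its weight is $k$. The \emph{value} of $B$ on $Y$ is the total weight of these pairs. A maximal matching shows the following.
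\begin{equation}\label{fanvalue}
\parbox{0.85\textwidth}{If neither $B$ nor any of its vertices has an $r$-fan to $Y$, then $B$ has at most $2r^2$ neighbours in $Y$, and so has value at most $4kr^2$ on $Y$.}
\end{equation}

Call a set $Y\ne V$ \emph{stuck} if every blob disjoint from $Y$ has value less than $T$ on $Y$. Let $P_0$ be a largest set that spans a $k$-connected bipartite subgraph. Then $P_0\ne V$, and $|P_0|>K$ by Corollary \ref{start}. No blob disjoint from $P_0$ has a $2k$-fan to it, since after a possible flip Lemma \ref{merge}$(ii)$ would give a larger set. So every such blob has value at most $m$ on $P_0$, and $P_0$ is stuck.

Choose a longest chain $P_0\subsetneq P_1\subsetneq\dots\subsetneq P_\ell$ of stuck sets such that, for $i\ge1$, every blob disjoint from $P_i$ has value at most $m$ on $P_i\setminus P_{i-1}$. Put $P=P_\ell$. A blob disjoint from $P$ is \emph{heavy} if its value on $P$ is at least $T-m$. We claim the following.
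\begin{equation}\label{heavy}
\parbox{0.85\textwidth}{If $P\subseteq P'\ne V$ and no blob disjoint from $P'$ has a $\beta$-fan to $P'\setminus P$, then some heavy blob is disjoint from $P'$.}
\end{equation}
If $P'\ne P$, then every blob disjoint from $P'$ has value at most $m$ on $P'\setminus P$ by \eqref{fanvalue}. So $P'$ is not stuck, by the choice of the chain, and \eqref{heavy} follows. If $P'=P$, apply this to $P\cup\{v\}$ for any $v\notin P$. That set is not $V$, since otherwise $v$ would have value at least $K$ on $P$.

Two disjoint heavy blobs \emph{agree} if at least $w-3m$ pairs $(x,c)$ with $x\in P$ are saturated for both.

\begin{lem}\label{agree}
Two disjoint heavy blobs that lie in a common blob disjoint from $P$ agree.
\end{lem}

\begin{proof}
Let $a_z$ and $b_z$ be the two weights of a pair $z$. Then $\sum_z\min(k,a_z+b_z)<T$, while $\sum_z a_z$ and $\sum_z b_z$ are at least $T-m$. Unless $(a_z,b_z)$ is $(0,0)$ or $(k,k)$, the number $\min(k,a_z+b_z)$ exceeds $a_z$ or $b_z$. So there are at most $2m$ such pairs, and at least $(T-m-2mk)/k$ pairs of type $(k,k)$.
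\end{proof}

We partition $V\setminus P$ into blobs, called \emph{pieces}, by repeating the following three steps until no vertex is left. All choices are made among the vertices not yet used.

\begin{enumerate}
\item Choose a heavy blob, which exists by \eqref{heavy}. As long as possible, either choose a further heavy blob that agrees with one chosen in this step, or replace two of these blobs that have $k$ common connectors by their union. The resulting blobs are the \emph{sources} of a new \emph{class} $\lambda$. They form a connected graph under agreement.
\item Let $W_\lambda$ be the union of these sources. As long as some blob has an $\alpha$-fan to $W_\lambda$, flip it if necessary, fix a good $\alpha/2$-fan from it to $W_\lambda$, and add it to $W_\lambda$ as a \emph{gate} of $\lambda$. The final coloured set $W_\lambda$ is the \emph{basin} of $\lambda$.
\item As long as some blob has a $\beta$-fan to the union of the pieces chosen so far, choose an inclusion-maximal such blob and fix its fan. This piece is a \emph{free gate}.
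\end{enumerate}

In every colouring used below, each piece has its original colouring or the flipped one. The construction has these properties.

\begin{enumerate}[$(a)$]
\item No blob in $W_\lambda$ has a $\beta$-fan to the pieces chosen before $W_\lambda$.
\item The fan of a free gate has fewer than $\alpha$ ends in each basin, and fewer than $2k$ ends in each free gate.
\item No blob disjoint from $P$ contains sources of two different classes.
\item A source that is a single vertex is its whole basin.
\end{enumerate}

Here $(a)$ and $(b)$ follow from the stopping rules, the maximality in Step 3 and Lemma \ref{merge}$(ii)$. For $(c)$, Lemma \ref{agree} shows that the later source, suitably flipped, could have been chosen in Step 1 of the earlier class. For $(d)$, a single vertex saturates no pair, and no blob has an $\alpha$-fan to it.

\subsection{Inside a Class}

In this subsection $W$ is the basin of one class, with its original colouring. The next lemma is where the earlier sets of the chain are used.

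\begin{lem}\label{nobad}
Let $A$ be a union of pieces that lies in a blob contained in $W$. Let $Z\subseteq W$ be a set of at most $3d$ vertices that meets every good edge between $A$ and $W\setminus A$. Then there are no $2k$ disjoint bad edges between $A\setminus Z$ and $W\setminus(A\cup Z)$.
\end{lem}

\begin{proof}
Suppose that there are. \emph{Discard} the pieces that consist of a single vertex of $Z$. In the fan of any other gate, at most $|Z|$ paths end in a discarded piece or on the other side of the partition $(A,W\setminus A)$. Hence the first undiscarded piece on each side is a source. So the class has at least two sources, and they are all solid by $(d)$.

\medskip\noindent\textbf{Labels.}
The \emph{label} of a source $p$ is the set of saturated pairs $(x,c)$, with $x\in P$, for which $x$ is not a connector of $p$. These $x$ are the \emph{label vertices} of $p$. A source saturates fewer than $w$ pairs. It agrees with some other source, and has fewer than $k$ connectors in common with it. So each label has $w-O(m)$ elements, and the labels of agreeing sources differ in $O(m)$ elements. Call two sources \emph{close} if their labels differ in $O(m)$ elements. We combine only boundedly many such estimates, and $w/m=C_0$ is large. Each of the sets $P_0$ and $P_i\setminus P_{i-1}$ contains at most $m$ label vertices of any source.

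A coloured label vertex \emph{fits} $p$ if it has $k$ good edges to $p$. Exactly one of its two colours makes it fit. We can \emph{link} distinct sources $p_1,\dots,p_q$ through a set $U\subseteq P$ as follows. Start with $p_1$ and its label vertices in $U$, coloured to fit it. Suppose that $p_j$ has at least $2k$ label vertices in the set built so far. Flip $p_j$ if necessary so that $k$ of them fit it. Then add $p_j$ and its remaining label vertices in $U$, coloured to fit it. By Lemma \ref{merge}$(ii)$ the result is a blob. Since $P_i$ is stuck, taking $U=P\setminus P_i$ gives the following.
\begin{equation}\label{nogain}
\parbox{0.85\textwidth}{If each $p_j$ with $j>1$ has $2k$ label vertices outside $P_i$ that are label vertices of earlier terms, then fewer than $w$ vertices of $P_i$ are label vertices of $p_1,\dots,p_q$.}
\end{equation}

Let $i_0$ be least such that some source $o$ has at least $0.6w$ label vertices in $P_{i_0}$. Call the vertices of $P\setminus P_{i_0}$ \emph{late}. Every source has at least $0.39w$ late label vertices. Take a spanning tree of the agreement graph, and list the sources starting from $o$, each after its parent. Colour each late label vertex to fit the first source that has it. A late label vertex of $p$ is \emph{right} for $p$ if it now fits $p$, and \emph{wrong} otherwise. There are two cases, which we treat together.

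\medskip\noindent\textbf{Case 1:} Some source has at least $0.1w$ wrong vertices. Let $a$ be the first such source, let $\mathcal T$ be the subtree formed by the sources up to $a$, and put $\mathcal A=\{a\}$.

\medskip\noindent\textbf{Case 2:} No source does. Let $\mathcal T$ be the whole tree, let $\mathcal A$ be the set of sources in $A$, and choose $a\in\mathcal A$.

\medskip
In both cases $\mathcal T$ contains $o$ and has at least two sources. Each of them has at least $0.28w$ right vertices, since in Case 1 the source $a$ is close to its parent. The members of $\mathcal A$ are close to $a$ by Lemma \ref{agree}.

\medskip\noindent\textbf{A thin set of linking vertices.}
For $i_0\le i\le\ell$, keep the edges of $\mathcal T$ whose ends have at least $2k$ common label vertices outside $P_i$, and let $\mathcal T_i$ be the component containing $a$. Let $\Lambda_i$ be the set of vertices of $P_i$ that are label vertices of members of $\mathcal T_i$. By \eqref{nogain}, $|\Lambda_i|<w$. We have $\mathcal T_{i_0}=\mathcal T$ and $\mathcal T_\ell=\{a\}$. Let $i_1$ be the last index with $\mathcal T_{i_1}=\mathcal T$.

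For $i>i_1$, choose a source $e_i\in\mathcal T_i$ that meets a deleted edge. It has $O(m)$ label vertices outside $P_i$. Note that $e_\ell=a$, and put $e_{i_1}=e_{i_1+1}$. For $i_1\le i\le\ell$, the set of label vertices of $e_i$ differs from $\Lambda_i$ in $O(m)$ elements, and so does that of $e_{i+1}$ when $i<\ell$. In particular $\Lambda_i$ has at least $0.38w$ late vertices. Also $e_{i_1}$ has at least $0.59w$ label vertices in $P_{i_0}$, because $o\in\mathcal T_{i_1}$.

Let $U$ be a minimal set of late vertices with $|U\cap\Lambda_i|\ge0.01w$ for all $i_1\le i\le\ell$. For each vertex, the indices $i$ for which it lies in $\Lambda_i$ form an interval. Among the intervals through a given $i$, only the $0.01w$ reaching furthest left and the $0.01w$ reaching furthest right can be needed. Hence $|U\cap\Lambda_i|\le0.02w$.

We claim that every $p\in\mathcal T$ has at most $0.03w$ label vertices in $U$. Let $i\in[i_1,\ell]$ be largest such that $p$ has at least $2k$ label vertices in $U\setminus P_i$, or let $i=i_1$ if there is no such index. Then $p$ has at most $2k+m$ label vertices in $U\setminus P_i$. Every vertex of $U\setminus P_i$ lies in some $\Lambda_{i'}$ with $i'>i$, so it is a label vertex of a member of $\mathcal T_i$. Thus $p$ belongs to $\mathcal T_i$ or can be appended to it in \eqref{nogain}. As $|\Lambda_i|\ge w-O(m)$, only $O(m)$ label vertices of $p$ lie in $P_i\setminus\Lambda_i$. This proves the claim.

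\medskip\noindent\textbf{Two blobs with opposite colourings.}
Root $\mathcal T$ at $a$. For $j\in\{0,1,2,3\}$, let $\mathcal S_j$ be the set of sources of $\mathcal T$ outside $\mathcal A$ whose depth is $j$ modulo $4$.

In Case 1, choose $j$ so that at most a quarter of the wrong vertices of $a$ received their colour from a member of $\mathcal S_j$. In Case 2, call the members of $\mathcal S_j$ \emph{$j$-dead}, and call a gate $j$-dead if more than half of its fan ends in $j$-dead pieces. By induction, no piece is $j$-dead for two values of $j$. Choose $j$ so that at least $k$ of our $2k$ bad edges have their end outside $A$ in a piece that is not $j$-dead. Call a piece \emph{alive} if it lies outside $A$ and is neither discarded nor $j$-dead. At least $\alpha/4-|Z|\ge k$ paths in the fan of an alive gate end in alive pieces.

Call the sources of $\mathcal T$ outside $\mathcal A\cup\mathcal S_j$ \emph{plain}. In both cases the choice of $j$ ensures that there is one. No two members of $\mathcal S_j$ are adjacent in $\mathcal T$, and the members of $\mathcal A$ are close to $a$. It follows that every source of $\mathcal T$ is close to a plain source, and also to a member of $\mathcal S_j\cup\{a\}$. It also follows that any two plain sources are joined by a sequence of plain sources in which consecutive terms are close.

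Two close sources of $\mathcal T$ have at least $0.24w$ common right vertices outside $U$. So the plain sources, together with their right vertices outside $U$, form a blob $B^+$. In Case 2, add all alive gates to $B^+$; it remains a blob.

Now replace each term of $a=e_\ell,e_{\ell-1},\dots,e_{i_1}$ by a close source in $\mathcal S_j\cup\{a\}$, keeping the first term $a$. Let $e^*$ replace $e_{i_1}$. Consecutive terms still have $0.01w-O(m)$ common label vertices in $U$. Link these sources through $U$, skipping repetitions and recolouring $U$ as the linking requires. This gives a blob $B^-$ disjoint from $B^+$. Flip $B^-$ if necessary so that $e^*$ does not have its original colouring.

Some plain source is close to $e^*$. The two have at least $0.58w$ common label vertices in $P_{i_0}$, and in $B^+\cup B^-$ they saturate both colours at each of them. So a blob that contains $B^+\cup B^-$ and avoids $P_{i_0}$ would have value at least $1.16kw>T$ on the stuck set $P_{i_0}$. It remains to find such a blob, and we use Lemma \ref{merge}$(ii)$.

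If $a$ has its original colouring in $B^-$, then the right vertices that it shares with a close plain source, outside $U$, give a good $k$-fan to $B^+$. So assume that $a$ is flipped. In Case 1, at least $0.075w-0.03w$ wrong vertices of $a$ lie in $B^+$, and they now fit $a$. This again gives a good $k$-fan.

In Case 2, add the other members of $\mathcal A$ to $B^-$, flipped. This is possible because all label vertices of $a$ in $U$ fit $a$, and these sources are close to $a$. Then add the undiscarded gates in $A$, flipped, using their fans. At least $k$ of our bad edges are now good edges from $B^-$ to $B^+$. In every case we have the required blob, a contradiction.
\end{proof}

We deduce that the whole basin can be built up from its edges to later pieces.

\begin{lem}\label{entries}
There is a sequence of distinct cells with union $W$, each of which has either a good $d$-fan to the union of the earlier cells in the sequence, or an $N$-fan to the pieces chosen after $W$.
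\end{lem}

\begin{proof}
Take a maximal such sequence of cells in $W$, with union $Y$. Let $X$ be the union of the pieces of $W$ that are not contained in $Y$, and suppose that $X\neq\emptyset$. Apply Lemma \ref{cover} to $X$ and its solid pieces. For some member $C$ with a private vertex, the number of shared vertices in $C$ plus the number of loose edges at its private vertices is at most $8k^2$. Let $A$ be the union of the pieces that contain a private vertex of $C$. Then $A\subseteq C$, and all vertices of $C\setminus A$ are shared. Since $C\not\subseteq Y$, the cell $C$ has neither kind of fan. Nor does any vertex of $W\setminus Y$.

Suppose that $|C|<s$. Then a private vertex $v$ of $C$ is a piece by itself, and $v\notin Y$. It has fewer than $s+8k^2+d<\alpha/2$ good edges in $W$, so it is not a gate. By $(d)$ we have $W=\{v\}$, and by $(a)$ the degree of $v$ is less than $T+\beta+N<K$. This is impossible.

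So $C$ is a blob. Let $Z$ consist of the shared vertices of $C$, the private vertices of $C$ that meet loose edges, and the vertices of a maximal good fan from $C$ to $Y$. Then $|Z|\le3d$ and $C\cap Y\subseteq Z$, and $Z$ meets every good edge between $A$ and $W\setminus A$. By Lemma \ref{nobad}, adding fewer than $4k$ vertices to $Z$ gives a set $Z'$ that meets all edges between $A$ and $W\setminus A$.

The set $A'=A\setminus Z'$ is nonempty, because $|A|\ge s-8k^2$. Its neighbours in $W\setminus A'$ lie in $Z'$. It has fewer than $T$ neighbours in $P$, and at most $2\beta^2$ in earlier pieces by $(a)$ and \eqref{fanvalue}. It has at most $2N^2$ neighbours in later pieces, since neither $C$ nor a vertex of $A'$ has an $N$-fan to them. The total is less than $K$, while $|P|>K$. This contradicts the connectivity of $G$.
\end{proof}

\subsection{Choosing Roots}

For each basin, fix a sequence as in Lemma \ref{entries}. Call its cells \emph{entries}, and fix a fan for each. The entry is \emph{inner} if this is a good $d$-fan to earlier entries, and \emph{outer} if it is an $N$-fan to later pieces. Append each solid source as a further inner entry, whose fan consists of $d$ of its own vertices. A source that is a single vertex is already an outer entry. In this way each source has a designated \emph{source entry}.

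The \emph{holder} of a path in the fan of an inner entry is the first entry that contains its end. The holder of a path in the fan of an outer entry or a free gate is the piece that contains its end. We define targets and owners recursively along each sequence.

\begin{itemize}
\item A path has \emph{owner} $\mu$ if its holder is a piece of $W_\mu$ or an entry with target $\mu$. Otherwise it has no owner.
\item Suppose that an entry is not a source entry and that at least a $1/t$ fraction of its paths have a common owner. Then we choose one such owner $\mu$ as its \emph{target}, and the paths with owner $\mu$ form its \emph{target fan}.
\end{itemize}

The owner of a path of an entry is always a later class. The basin of a target has at least $N/t$ vertices, so its sources are solid.

A \emph{demand} is a free gate, or an entry without a target, at least half of whose paths have an owner. Select $f$ such paths, where $f$ is half the size of the fan. There are three \emph{kinds} of demand: free gates, outer entries and inner entries, with $f=\beta/2$, $N/2$ and $d/2$ respectively. By $(b)$ and the definition of a target,
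\begin{equation}\label{spread}
\parbox{0.85\textwidth}{a demand that is not a source entry has at most $2f/t$ paths with any one owner.}
\end{equation}

For each kind separately, we go through the demands in any order and build a set of \emph{roots}, initially empty. A solid subset of a basin is \emph{full} if it contains at least $f$ roots. A vertex is \emph{available} if it is a root or lies in a full set. A selected path is available if its end is available, or if the demand is solid and its start is available. If more than $f/2$ selected paths of the current demand are unavailable, we call the demand a \emph{leader} and these paths \emph{new}. Their ends then become roots, and so do their starts if the demand is solid.

Let $L$ be the total number of leaders. Each leader adds at most $2f$ roots, and no root is added to a set that is already full. So for each kind,
\begin{equation}\label{cap}
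\parbox{0.85\textwidth}{there are at most $2fL$ roots, and every cell in a basin contains at most $3f$ of them.}
\end{equation}
The first entry of the last basin is outer, so there is a free gate. The first free gate is a demand, and the first demand of any kind is a leader. Hence $L\ge1$.

Each entry that has no target and is not a leader gets a \emph{reduced fan}. If it is a demand, this consists of its available selected paths; when the demand is solid, a path with an available start is replaced by that start. Otherwise it consists of the paths that have no owner. A reduced fan has at least a quarter of the original size. From now on, availability always refers to the kind of the entry or gate in question.

\subsection{A Random Colouring}

Call the basins, and the free gates that are leaders, \emph{seeds}. Make each seed \emph{active} or \emph{passive}, and flip it or not, by independent fair choices.

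Then treat the other free gates in order. A path of such a gate is \emph{usable} if it ends at an available vertex of a passive basin, or if its holder is a passive free gate or a grounded free gate. The gate is \emph{grounded} if it has at least $\beta/10$ usable paths. In that case we flip it if fewer than half of its usable paths are good. Ungrounded gates keep their colouring. This colours all of $V\setminus P$.

Leaders, full sets and grounded gates are \emph{counted}. An entry with a reduced fan is counted if at least an eighth of the paths of that fan are good and either end at an available vertex or have a counted holder. Next we define the \emph{supplied} pieces and entries, again recursively.

\begin{itemize}
\item A source is supplied if its source entry is counted.
\item A gate of a class is supplied if at least a quarter of its fan ends in supplied pieces.
\item An entry with a target is supplied if at least an eighth of the paths of its target fan are good and have a supplied holder.
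\end{itemize}

A new path of a leader \emph{succeeds} if it is good and its holder is supplied. Give it weight $1/f$, and let $S$ be the total weight of the successful paths.

\begin{lem}\label{lower}
The expectation of $S$ is at least $L/100$.
\end{lem}

\begin{proof}
Fix a leader, and let $\Sigma$ be the seed that contains it.

Suppose first that $\Sigma$ is a free gate. Consider the entries that have no target and are not demands. Call such an entry \emph{captured} if more than half of its reduced fan has $\Sigma$ or a captured entry as holder. If there is a captured entry, then $\Sigma$ is solid. By induction and Lemma \ref{merge}$(ii)$, each captured entry of a class $\mu$ lies, for one of the two colourings of $W_\mu$, in a solid subset of $\Sigma\cup W_\mu$ that contains $\Sigma$. By $(c)$, therefore, at most one class has a captured source entry. Ignore the new paths owned by that class; by $(b)$ there are fewer than $\alpha$ of them. If $\Sigma$ is a basin, call no entry captured and ignore no path.

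At least $0.4f$ new paths remain. It suffices to show that each succeeds with probability at least $1/32$. Fix one, with owner $\mu$. With probability $1/4$, both $W_\mu$ and $\Sigma$ are active. Condition on this event, on the flips of the other seeds, and on the unordered partition of the other seeds into two groups according to their activity. Eight equally likely options remain. They specify which group is passive, whether $W_\mu$ is flipped, and whether $\Sigma$ is flipped. We show that the path succeeds in one of them.

First, every free gate that is not a leader is grounded for at least one choice of the passive group. Indeed, at least $\beta/4$ of its paths end at available vertices of basins or in free gates. By $(b)$, at least $\beta/5$ of these avoid $W_\mu$ and $\Sigma$. By induction each of those is usable for one of the two choices, so $\beta/10$ are usable for the same choice. Whether the gate is grounded, and how it is coloured, does not depend on the flips of $W_\mu$ and $\Sigma$.

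Call a choice of the passive group together with a colouring of $W_\mu$ a \emph{setting}; there are four settings. We claim that every uncaptured entry of $\mu$ without a target is counted in some setting, for both colourings of $\Sigma$. This is clear for leaders. Otherwise, at least half of its reduced fan consists of paths that avoid $\Sigma$ and either end at an available vertex or have an uncaptured holder. Here we use that if $\Sigma$ is a basin, then it precedes $W_\mu$.

Each of these paths meets the requirement for being counted in some setting. For a path inside $W_\mu$, this follows from availability or by induction. For a path that leaves $W_\mu$, choose the passive group so that its holder is grounded, if that is needed, and then colour $W_\mu$ to make the path good. One setting serves a quarter of these paths, which proves the claim.

In particular, every source of $\mu$ is supplied in some setting, for both colourings of $\Sigma$. By induction and the pigeonhole principle, the same holds for every gate of $\mu$. If our leader is a free gate or an outer entry, choose a setting in which the holder of our path is supplied, and colour $\Sigma$ to make the path good.

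If our leader is an inner entry, then the path is always good, and its holder is an entry of $\Sigma$ with target $\mu$. By the previous paragraph, each path in the target fan of an outer entry of $\Sigma$ with target $\mu$ is good and has a supplied holder in one of the eight options. One more induction shows that every entry of $\Sigma$ with target $\mu$ is supplied in one of the eight options.
\end{proof}

\subsection{The Final Count}

The following lemma contradicts Lemma \ref{lower}.

\begin{lem}\label{upper}
In every outcome, $S<L/100$.
\end{lem}

\begin{proof}
We first cover the counted and supplied cells, by applying Lemma \ref{closure} four times. In the first three applications, $X$ is the set of roots of one kind. The initial cells are the leaders of that kind and the cover found so far. They are followed by the full sets of that kind, and then by, respectively,
\begin{itemize}
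\item the grounded gates, with $r=\beta/20$;
\item the other counted outer entries, with $r=N/32$;
\item the other counted inner entries, with $r=d/32$.
\end{itemize}
In the fourth application $X=\emptyset$, and the cover found so far is followed by the supplied gates and entries, with $r=d/(8t)$. By \eqref{cap}, we obtain a cover by $O(k^2L\log t)$ cells, all disjoint from $P$.

Apply Lemma \ref{cover} to the union of these cells. Let $\mathcal A$ consist of the solid ones among them and all solid counted or supplied cells. Every member of the resulting family $\mathcal C$ that has a private vertex contains one of the covering cells, and different members contain different ones. So $\sigma+e=O(k^4L\log t)$. Let $\Delta$ be the set of shared vertices and ends of loose edges. Then
\begin{equation}\label{boundary}
|\Delta|+\sigma=O(k^4L\log t).
\end{equation}
Consider a good path that starts in a member $C$ and ends in a different member $C'$. Directly from the definitions,
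\begin{equation}\label{cross}
\parbox{0.85\textwidth}{its start lies in $\Delta$ if the start belongs to $C'$, and its end lies in $\Delta$ otherwise.}
\end{equation}
A supplied piece of $W_\mu$, or a supplied entry with target $\mu$, is \emph{marked} if it lies in a member of $\mathcal C$ that contains a source of $\mu$. Supplied sources are marked. We bound the contribution to $S$ from three types of holder.

\medskip\noindent\textbf{Marked holders.}
For each successful path with a marked holder, choose a member $C'$ that witnesses this. We claim that a member containing a leader is chosen for at most $2f/t$ paths of that leader.

Suppose first that the member has at least $s$ vertices. By $(c)$ it contains sources of only one class. So the claim follows from \eqref{spread}, unless the leader is a source entry, in which case the member is never chosen. If the member has fewer than $s$ vertices, then it contains no solid source. So it can be chosen only for a free gate or an outer entry, and then for fewer than $s\le2f/t$ paths.

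For a solid leader, fix a member $C$ that contains it. By \eqref{cross}, each of its paths with $C'\ne C$ has its start or end in $\Delta$. For a leader $\{x\}$, each of its paths with $x\notin C'$ has its end in $\Delta$. The vertices of $\Delta$ found in this way are roots added by that leader, and a vertex is added at most once for each kind. The remaining paths of a leader use the member $C$, or a member containing $x$. Over all leaders there are at most $L+\sigma$ such members, counted with multiplicity. So marked holders contribute at most
$$\frac{6|\Delta|}{d}+\frac{2(L+\sigma)}{t}.$$

\medskip\noindent\textbf{Unmarked pieces.}
An unmarked supplied piece is a gate with a good $\alpha/8$-fan to earlier supplied pieces of its basin. By \eqref{cross}, a path of this fan that ends in a marked piece either ends in $\Delta$ or, if the gate is solid, can be replaced by its start in $\Delta$. So the gate has a good $\alpha/8$-fan to $\Delta$ and the earlier unmarked supplied pieces. Apply Lemma \ref{closure} in each basin. The unmarked supplied pieces are then covered by a family $\mathcal U$ of cells, each inside a basin, with
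$$|\mathcal U|=O(k^2|\Delta|\log t/\alpha).$$
By \eqref{cap}, these holders contribute at most $6|\mathcal U|=O(|\Delta|/t)$.

\medskip\noindent\textbf{Unmarked entries.}
For each cell of $\mathcal U$, some $2\beta$ vertices meet all its edges to earlier basins. This follows from $(a)$ if the cell is a blob, and otherwise the cell has fewer than $s$ vertices. Let $X_1$ consist of these vertices and $\Delta$. Then
$$|X_1|=O(k^2t|\Delta|\log t).$$
An unmarked supplied outer entry has a fan of $N/(8t)$ edges to supplied pieces of a later basin. By \eqref{cross} and the choice of $X_1$, each of these edges meets $X_1$. By $(a)$, at most $\beta|X_1|$ edges go from a vertex of $X_1$ in a basin to an earlier basin.

It follows that those of these entries that are single vertices lie in a set $X_2\supseteq X_1$ of size at most $2|X_1|$. Each solid one has $N/(8t)$ vertices in a fixed set of size at most $2\beta|X_1|$. By Lemma \ref{closure}, applied in each basin, the solid ones are covered by $O(|X_1|/t^4)$ cells.

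By \eqref{cross} again, an unmarked supplied inner entry has a good $d/(8t)$-fan to $\Delta$ and the earlier unmarked supplied entries of its basin. A last application of Lemma \ref{closure} in each basin covers all unmarked supplied entries by $X_2$ together with $O(k^2|X_1|\log t/t^3)$ cells. By \eqref{cap}, these holders contribute at most
$$\frac{2|X_2|}{d}+O\left(\frac{k^2|X_1|\log t}{t^3}\right)=O\left(\frac{k^4|\Delta|\log^2t}{t^2}\right)=O\left(\frac{|\Delta|}{t}\right).$$

Adding the three contributions and using \eqref{boundary}, we obtain
$$S=O\left(\frac{L+|\Delta|+\sigma}{t}\right)=O\left(\frac{k^4\log t}{t}\,L\right).$$
Since $t=C_0k^5$ and $L\ge1$, this is less than $L/100$ when $C_0$ is large enough.
\end{proof}

Lemmas \ref{lower} and \ref{upper} cannot both hold. Hence $G$ has a spanning bipartite $k$-connected subgraph, and Theorem \ref{main} is proved. \qed

\end{document}
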